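\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bB}{\mathbf B}
\newcommand{\bD}{\mathbf D}
\newcommand{\bH}{\mathbf H}
\newcommand{\bI}{\mathbf I}
\newcommand{\bd}{\mathbf d}
\newcommand{\p}{\mathbf p}
\newcommand{\mass}{\mathbf M}
\newcommand{\cH}{\mathcal H}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sing}{\operatorname{Sing}}
\newcommand{\reg}{\operatorname{Reg}}
\newcommand{\supp}{\operatorname{spt}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}

\title[Minimizing currents with real coefficients]{Regularity theory for $2$-dimensional mass minimizing currents with real coefficients}
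\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $2$-dimensional cycles which minimize mass among currents with real coefficients, in a Riemannian manifold of any dimension. We prove that each of them is a countable sum of classical minimal surfaces with constant weights, plus a remainder whose points of positive density form a set of logarithmic capacity zero. In particular, Chang's theorem on the discreteness of the singular set holds for real multiplicities bounded from below. No smooth calibration is assumed.
\end{abstract}

\maketitle

The least area problem can be posed with integer or with real coefficients. For integer coefficients, $2$-dimensional solutions have isolated interior singularities. This is a theorem of Chang \cite{Chang}, based on Almgren's work \cite{Alm}, and its proof was completed by De Lellis, Spadaro and Spolaor in \cite{DSS1,DSS2,DSS3}.

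The problem with real coefficients was studied by Federer in \cite{Fed2}. It is convex, it is dual to the search for a calibration, and its minimum value in a homology class is the stable norm. Its solutions can be diffuse, and a priori their multiplicity can vary continuously along a sheet. In codimension one the coarea formula writes them as superpositions of integral minimizers, see \cite{AB,BC}. In higher codimension normal currents admit no such decomposition in general \cite{Zw,Sch}, and the known regularity theory does not apply. The purpose of this note is to extend Chang's theorem to this setting.

Throughout, mass is dual to comass as in \cite[4.1.7]{Fed}, and a set is called discrete if it has no accumulation point in the ambient manifold.

\begin{definition}\label{d:main}
Let $\Sigma$ be a smooth Riemannian manifold without boundary.
\begin{itemize}
\item[(a)] A \emph{real cycle} is a $2$-dimensional current $T$ in $\Sigma$ with locally finite mass and $\partial T=0$. It is \emph{minimizing} if every point has a neighborhood $O$ such that $\|T\|(O)\le\|T+Z\|(O)$ for all real cycles $Z$ with compact support in $O$.
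\item[(b)] A \emph{classical minimal surface} is the closure $C$ of a connected, oriented, smoothly embedded minimal surface $M$ of locally finite area, such that $C\setminus M$ is discrete.
\end{itemize}
\end{definition}

Solutions of the real Plateau problem satisfy (a) away from their boundary. A minimizing real cycle has a density $\Theta(T,x)=\lim_{r\downarrow0}\|T\|(\bB_r(x))/\pi r^2$ at every point. We write $\reg(T)$ for the set of points of $\supp(T)$ near which $T$ is a constant multiple of a smooth embedded surface, and $\sing(T)=\supp(T)\setminus\reg(T)$. A set has \emph{logarithmic capacity zero} if it carries no probability measure $\nu$ with $\iint\log^+(1/\operatorname{dist}(x,y))\,d\nu\,d\nu<\infty$. By Frostman's lemma, a Borel set with this property has Hausdorff dimension zero.

\begin{theorem}\label{t:main}
Let $T$ be a minimizing real cycle. There are at most countably many distinct classical minimal surfaces $C_j$, constants $\lambda_j>0$ and a minimizing real cycle $R$ such that
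\[
T=\sum_j\lambda_j\cur{C_j}+R,\qquad \|T\|=\sum_j\lambda_j\,\cH^2\res C_j+\|R\|,
\]
and the following holds.
\begin{itemize}
\item[(i)] Each $\cur{C_j}$ is a minimizing integral cycle. For every $c>0$ the family $\{C_j:\lambda_j\ge c\}$ is locally finite, and outside a discrete set its members are smooth and pairwise disjoint.
\item[(ii)] The set $\{\Theta(R,\cdot)>0\}$ has logarithmic capacity zero.
\item[(iii)] $\Theta(T,x)=\sum_j\lambda_j\Theta(\cur{C_j},x)+\Theta(R,x)$ for every $x\in\Sigma$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{c:chang}
Let $T$ be a minimizing real cycle which is rectifiable, with real multiplicity. Then $R=0$, and for every $c>0$ the set $\{\Theta(T,\cdot)\ge c\}$ is the union of $\bigcup_{\lambda_j\ge c}C_j$ and a discrete set. If the multiplicity is bounded from below by a positive constant, then $\sing(T)$ is discrete.
\end{corollary}

The lower bound is needed for the last statement: a sum of a dense family of parallel planes, with summable positive weights, is minimizing and has no regular point.

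When $\Sigma$ is closed, let $\|h\|$ denote the least mass of a real cycle in the class $h\in H_2(\Sigma;\R)$.

\begin{corollary}\label{c:stable}
Let $\Sigma$ be closed and $h\in H_2(\Sigma;\R)\setminus\{0\}$.
\begin{itemize}
\item[(i)] Assume that the smallest face of the unit ball of $\|\cdot\|$ containing $h/\|h\|$ contains no positive multiple of an integral class. Then, for every minimizer $T$ in $h$, the set $\{\Theta(T,\cdot)>0\}$ has logarithmic capacity zero.
\item[(ii)] Assume that $h$ is integral. Then some multiple $kh$, $k\in\mathbb N\setminus\{0\}$, contains an integral cycle of mass $k\|h\|$ if and only if $h$ contains a rectifiable minimizer.
\end{itemize}
\end{corollary}

If $T$ is calibrated by a K\"ahler form, Theorem \ref{t:main} is a consequence of Siu's theorem \cite{Siu}, which was preceded by King's theorem \cite{King} for integer multiplicities. Related results for almost complex structures are in \cite{Elk,Bel,TWZZ}, and for pluriharmonic currents in \cite{DNN}. All these works start from a smooth complex or almost complex structure, while duality provides a general minimizer only with a bounded measurable calibration. For such minimizers in higher codimension, the best previous result known to us is Allard's theorem \cite{All}: under a lower bound on the density, the regular set is open and dense in the support. The recent almost everywhere regularity theorem for stationary varifolds \cite{OAI} concerns integer multiplicities.

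We fall short of the full analogue of Siu's theorem in one respect. For the diffuse part $R$ we do not know whether $\{\Theta(R,\cdot)\ge c\}$ is discrete, or even countable.

The proof has a parallel in the blow-up analysis of \cite{DSS3}. There the separation of the sheets is measured by a frequency function. Comparison with competitors, together with a correction built from the semicalibration, makes this function almost monotone. Its boundedness then forces the sheets either to coincide or to come apart at a definite rate. A real cycle can have a continuum of sheets, so that no multivalued approximation and no center manifold is available. We therefore compare every sheet with all the others, through the quantity
\begin{equation}\label{e:intro}
\rho^{-4}\iint_{|x-y|<\rho}|\tau_x-\tau_y|^2\,d\|T\|(x)\,d\|T\|(y),
\end{equation}
where $\tau_x$ stands for the tangent plane at $x$. It plays the role of the frequency: for the union of the graphs of $0$ and of $w\mapsto w^k$ in $\mathbb C^2$, the pairs on different sheets contribute a fixed multiple of $k$. We prove that \eqref{e:intro} is almost monotone and grows at most like $\log(1/\rho)$. This is slow enough to prevent mass from peeling off a sheet, so that the density is constant along $T$. Its level sets are then integral minimizers, to which \cite{DSS3} applies.

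Some ideas are borrowed. Studying $T\times T$ near the diagonal is customary in the intersection theory of positive currents, see \cite{DiSi}. The functions $u_L$ below are normalized versions of Skoda's potential \cite{Sko}. Lemma \ref{l:planes} is a quantitative form of Morgan's criterion for pairs of planes \cite{Mor}, and Lemma \ref{l:retract} uses Glaeser's inequality \cite{Gl}.

In Section \ref{s:prelim} we state the constancy of the density, Theorem \ref{t:key}, and deduce from it the results above. The rest of the note proves it. Section \ref{s:cal} constructs an approximate calibration at each scale, Section \ref{s:freq} contains the almost monotonicity formula, and Section \ref{s:end} concludes.

\section{Preliminaries and the constancy of the density}\label{s:prelim}

\subsection{Notation and main assumption}
We embed $\Sigma$ isometrically in $\R^N$, with $N\ge4$. Open balls of $\R^N$ are denoted by $\bB_r(x)$, and $\bB_r=\bB_r(0)$. The letters $\tau,\sigma$ denote unit simple $2$-vectors and also the planes which they orient. We write $z^{\perp\sigma}$ for the component of a vector $z$ orthogonal to $\sigma$, and $\nabla_\tau u$ for the projection of $\nabla u$ on $\tau$. If $\xi\in\tau$ is a unit vector, then
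\begin{equation}\label{e:tilt}
|\xi^{\perp\sigma}|=|\xi\wedge\sigma|=|\xi\wedge(\sigma-\tau)|\le|\tau-\sigma|.
\end{equation}
We identify $2$-forms with skew matrices through $A(\xi\wedge\eta)=\langle A\xi,\eta\rangle$. The comass is then the operator norm $\|A\|$.

After a translation and a dilation, the following holds around any given point.

\begin{assumption}\label{a:main}
$0\in\Sigma$ and $\Sigma\cap\bB_8$ is relatively closed in $\bB_8$, with bounded second fundamental form. The nearest point projection $\p:\bB_6\to\Sigma\cap\bB_7$ is smooth, with bounded derivatives. The real cycle $T$ has finite mass in $\bB_8$, and the inequality in Definition \ref{d:main}(a) holds with $O=\Sigma\cap\bB_8$.
\end{assumption}

Constants $C$ may depend on $\Sigma$, $N$ and $\|T\|(\bB_8)$. We set $\mu=\|T\|$ and $\Theta=\Theta(T,\cdot)$.

The $2$-vector $\vec T(x)$ has mass one, so it is a convex combination of unit simple $2$-vectors tangent to $\Sigma$. Choosing the combinations measurably, we obtain a measure $V$ on pairs $(x,\tau)$ whose projection is $\mu$ and such that
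\[
T(\alpha)=\int\alpha_x(\tau)\,dV(x,\tau)\qquad\text{for every $2$-form $\alpha$.}
\]
The symbol $\int_E\dots dV$ means integration over the pairs whose base point lies in $E$.

\subsection{First variation}
For a vector field $X$ we denote by $X^N$ its component normal to $\Sigma$.

\begin{lemma}\label{l:basic}
Under Assumption \ref{a:main} the following holds.
\begin{itemize}
\item[(i)] $\left|\int\dv_\tau X\,dV\right|\le C\int|X^N|\,d\mu$ for every $X\in C^1_c(\bB_8,\R^N)$.
\item[(ii)] $\Theta$ exists and is upper semicontinuous. For $x\in\bB_4$, $r\le4$ and $s\le1$ we have
\[
\mu(\bB_r(x))\le Cr^2,\qquad m_s(x):=\int_{\bB_s(x)}\frac{|(y-x)^{\perp\sigma}|^2}{|y-x|^4}\,dV(y,\sigma)\le C .
\]
Moreover $\Theta(x)\le C_\Sigma\,\mu(\bB_1(x))$, with $C_\Sigma$ independent of $T$.
\item[(iii)] If $g\ge0$ is a bounded Borel function and $\partial(gT)=0$, then $gT$ is minimizing.
\end{itemize}
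\end{lemma}

\begin{proof}
Let $\Phi_t$ be the flow of a field tangent to $\Sigma$. By minimality,
\[
\mass(T)\le\mass((\Phi_t)_\sharp T)\le\int|\Lambda^2D\Phi_t\,\tau|\,dV,
\]
with equality at $t=0$. Hence the first variation of $V$ vanishes on tangent fields. Since $|\dv_\tau X^N|\le C|X^N|$, this gives (i). Statement (ii) is the monotonicity formula for varifolds with bounded mean curvature, see \cite[\S\S17, 40]{Sim}. For (iii) we may assume $g\le1$. Then, for every admissible $Z$,
\[
\mass(gT)+\mass((1-g)T)=\mass(T)\le\mass(T+Z)\le\mass(gT+Z)+\mass((1-g)T).\qedhere
\]
\end{proof}

\subsection{The main statement}
The next theorem says that $\Theta$ has zero derivative along $T$.

\begin{theorem}[Constancy of the density]\label{t:key}
Under Assumption \ref{a:main} there are functions $u_L\in C^1(\bB_2)$, $L\ge1$, such that $0\le u_L\le C$, $u_L(x)\to\Theta(x)$ as $L\to\infty$ for every $x\in\bB_2$, and
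\begin{equation}\label{e:key}
\sup_L\int_{\bB_2}|\nabla_\tau u_L|^2\,dV<\infty,\qquad\lim_{L\to\infty}\int_{\bB_2}|\nabla_\tau u_L|\,dV=0 .
\end{equation}
\end{theorem}

We shall combine it with the regularity theorem for integer coefficients.

\begin{theorem}[{\cite{Chang}, \cite[Theorem 0.2]{DSS3}}]\label{t:chang}
Let $S$ be a $2$-dimensional locally integral cycle in a smooth Riemannian manifold, which locally minimizes mass among integral currents. Then $\sing(S)$ is discrete.
\end{theorem}

\subsection{Proof of Theorem \ref{t:main}}
We divide the argument into four steps.

\medskip
\noindent{\bf Step 1.} Let $\psi\in C^1(\R)$ be bounded and let $\alpha$ be a smooth $1$-form with compact support in $\bB_2$. Since $\partial T=0$,
\[
T(\psi(u_L)\,d\alpha)=-T(\psi'(u_L)\,du_L\wedge\alpha).
\]
The right hand side tends to $0$ by \eqref{e:key}. Hence $\psi(\Theta)T$ has no boundary in $\bB_2$ and, the base point being arbitrary, it is a real cycle in $\Sigma$. This property is preserved by bounded pointwise limits of $\psi$, so it holds for all bounded Borel functions $\psi$. By Lemma \ref{l:basic}(iii), for every $c>0$ the currents
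\[
T_c:=T\res\{\Theta\ge c\},\qquad S_c:=\Theta^{-1}T_c,\qquad R:=T\res\{\Theta=0\}
\]
are minimizing real cycles.

\medskip
\noindent{\bf Step 2.} By the differentiation theorem for measures, $T_c$ has density $\Theta\ge c$ at $\|T_c\|$-a.e.\ point. By Lemma \ref{l:basic}(i), applied to $T_c$, and Allard's rectifiability theorem \cite[Theorem 42.4]{Sim}, the varifold $V\res\{\Theta\ge c\}$ is rectifiable with multiplicity $\Theta$. At almost every point only one orientation of the tangent plane occurs, because the barycenter $\vec T$ has mass one. Thus $S_c$ is a locally integral cycle of multiplicity one, and $\sing(S_c)$ is discrete by Theorem \ref{t:chang}.

Let $M$ be a connected component of $\reg(S_c)$. Its closure is a classical minimal surface. Since $T_c=\Theta S_c$ is a cycle, the constancy theorem shows that $\Theta$ is a.e.\ equal to a constant $\lambda(M)\ge c$ on $M$. The boundary of $\cur M$ is supported in $\sing(S_c)$. It vanishes, because cutting off at scale $r$ around a singular point produces an error $O(r)$, by the quadratic area bound. So $\cur M$ is minimizing, by Lemma \ref{l:basic}(iii). Its density is at least $1$ on $\overline M$, and hence Lemma \ref{l:basic}(ii) shows that only finitely many components meet a given compact set. We conclude that $T_c=\sum_M\lambda(M)\cur M$, and that the sum is locally finite.

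If $c'<c$, the components of $\reg(S_{c'})$ of weight at least $c$ are those of $\reg(S_c)$ with a discrete set removed. They therefore have the same closures. Let $C_j$ be the closures obtained as $c\downarrow0$ and let $\lambda_j$ be their weights. This gives the decomposition and (i).

\medskip
\noindent{\bf Step 3.} Set $T^\delta:=T\res\{0<\Theta<\delta\}$. Then
\begin{equation}\label{e:tail}
\Theta=\sum_{\lambda_j\ge\delta}\lambda_j\Theta(\cur{C_j},\cdot)+\Theta(T^\delta,\cdot)+\Theta(R,\cdot).
\end{equation}
The mass of $T^\delta$ tends to $0$ locally as $\delta\downarrow0$. By Lemma \ref{l:basic}(ii), $\Theta(T^\delta,\cdot)\to0$ locally uniformly. This proves (iii).

\medskip
\noindent{\bf Step 4.} Since $\Theta(R,\cdot)\le\Theta$, the density of $R$ vanishes $\|R\|$-a.e. To prove (ii) we may thus replace $T$ with $R$ and assume that $\Theta=0$ $\mu$-a.e. If (ii) fails, after localizing we find $c>0$ and a probability measure $\nu$ of finite logarithmic energy carried by $\bB_1\cap\{\Theta\ge c\}$.

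Fix a nonnegative $\zeta\in C_c^\infty(\bB_2)$ equal to $1$ on $\bB_1$, and set $v_L=\zeta u_L$. For $x\in\bB_1$ put $z=y-x$ and use Lemma \ref{l:basic}(i) with $X(y)=v_L(y)\,z/(|z|^2+\varepsilon^2)$. We have
\[
\dv_\sigma\frac{z}{|z|^2+\varepsilon^2}\ge\frac{2\varepsilon^2}{(|z|^2+\varepsilon^2)^2},
\]
and so, letting $\varepsilon\downarrow0$,
\[
2\pi\,\Theta(x)\,u_L(x)\le C\int\frac{|\nabla_\sigma v_L|+v_L}{|y-x|}\,dV(y,\sigma).
\]
Integrating in $\nu$ and setting $U(y)=\int|y-x|^{-1}d\nu(x)$, we get
\begin{equation}\label{e:cap}
2\pi c\int u_L\,d\nu\le C\int_{\bB_2}\big(|\nabla_\sigma v_L|+v_L\big)\,U\,dV .
\end{equation}
The quadratic area bound gives
\[
\int_{\bB_2}\frac{d\mu(y)}{|y-x|\,|y-x'|}\le C\big(1+\big|\log|x-x'|\big|\big),
\]
so that $U\in L^2(\bB_2,\mu)$. By Theorem \ref{t:key}, the functions $|\nabla_\sigma v_L|+v_L$ are bounded in $L^2(V)$ and tend to $0$ in $L^1(V)$. They therefore tend to $0$ weakly in $L^2(V)$, and the right hand side of \eqref{e:cap} tends to $0$. The left hand side has limit at least $2\pi c^2$. This contradiction proves (ii). \qed

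\subsection{Proof of Corollary \ref{c:chang}}
If $T$ is rectifiable, then $\Theta>0$ $\mu$-a.e., and so $R=0$. Clearly $\Theta\ge\lambda_j$ on $C_j$. Fix $c>0$ and a compact set $K$. By Theorem \ref{t:main}(i) there is $\eta\in(0,c/2)$ such that no $C_j$ meeting $K$ has weight in $(c-\eta,c)$. Choose $\delta<\eta$ with $\Theta(T^\delta,\cdot)<\eta$ on $K$. If $x\in K\setminus\sing(S_\delta)$ lies on no $C_j$ with $\lambda_j\ge c$, then the sum in \eqref{e:tail} is at most $c-\eta$ at $x$, and hence $\Theta(x)<c$. Since $K\cap\sing(S_\delta)$ is finite, the description of $\{\Theta\ge c\}$ follows. Finally, if $\Theta\ge c$ $\mu$-a.e., then $T=T_c$ and $\sing(T)\subset\sing(S_c)$. \qed

\subsection{Proof of Corollary \ref{c:stable}}
Let $T$ be a minimizer in $h$. Cycles supported in small balls are boundaries, so Theorem \ref{t:main} applies. The proof of Lemma \ref{l:basic}(iii) shows that every cycle $gT$, with $g\ge0$ bounded, minimizes mass in its own class. If some $C_j$ is present and $h_j$ is its class, we deduce that
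\[
\|h_j\|=\cH^2(C_j)>0,\qquad\|h\|=\lambda_j\|h_j\|+\|h-\lambda_jh_j\|.
\]
Then $h_j/\|h_j\|$ belongs to the smallest face containing $h/\|h\|$. This proves (i).

In (ii), the ``only if'' part is clear. Conversely, let $T$ be rectifiable, so that $h=\sum_j\lambda_jh_j$. The areas of the $C_j$ are bounded from below, and thus $\sum_j\lambda_j<\infty$. In a finite dimensional space, a convergent countable convex combination lies in the convex hull of its terms. By Carath\'eodory's theorem, $h=\sum_{j\in J}r_jh_j$ with $J$ finite, $r_j>0$ and the $h_j$ linearly independent. As $h$ and the $h_j$ are integral, the $r_j$ are rational. The cycle $\sum_{j\in J}r_j\cur{C_j}$ has the form $gT$, so its mass is $\|h\|$. A multiple of it is integral. \qed

\section{Approximate calibrations}\label{s:cal}

We now use minimality in its full strength. At each scale $\rho$ we find a $2$-form which calibrates $T$ up to an error $\rho^2$, and whose derivative \emph{along} $T$ is bounded in $L^2$ independently of $\rho$. Its transversal derivative may well be of order $\rho^{-1}$.

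\begin{proposition}\label{p:cal}
Under Assumption \ref{a:main} there are $\rho_0\in(0,\frac14)$ and $C$ with the following property. For every $\rho\le\rho_0$ there are a smooth $2$-form $A$ on $\bB_4$ and a Borel function $\bd\ge0$ such that
\begin{equation}\label{e:d}
\int_{\bB_4}\bd\,dV\le C\rho^2
\end{equation}
and, for every $x\in\Sigma\cap\bB_3$:
\begin{itemize}
\item[(i)] $\|A(x)\|\le1$;
\item[(ii)] $1-A(x)(\sigma)\le C\,\bd(y,\sigma)$ whenever $y\in\Sigma$, $|y-x|\le\rho$ and $\sigma\subset T_y\Sigma$;
\item[(iii)] $|D_\xi A(x)|\le C\rho^{-1}\,\bd(x,\tau)^{1/2}$ whenever $\tau\subset T_x\Sigma$ and $\xi\in\tau$ is a unit vector.
\end{itemize}
\end{proposition}

\subsection{Proof of Proposition \ref{p:cal}: Step 1}
We start with the duality argument of \cite{Fed2}. Let $K=\Sigma\cap\overline{\bB}_7$. Consider the continuous $2$-forms of $\Sigma$ over $K$, normed by the supremum of the comass, and the subspace of the restrictions of smooth exact forms. By the Hahn--Banach theorem, the norm of $T\res K$ on this subspace is the mass of a current $T'$ supported in $K$ with $\partial T'=\partial(T\res K)$. Testing minimality with $Z=T'-T\res K$ gives $\mass(T')\ge\mu(K)$. Hence there is a smooth form $\omega=d\alpha$ on $\Sigma\cap\bB_8$ such that
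\begin{equation}\label{e:dual}
\|\omega\|\le1\ \text{ on }K,\qquad\int_K(1-\omega(\sigma))\,dV\le\rho^2 .
\end{equation}
No bound on the derivatives of $\omega$ will be used.

Set $\bar\omega=\p^*\omega$, which is closed on $\bB_6$, and define
\begin{gather*}
J(p,\sigma)=|\Lambda^2D\p(p)\,\sigma|,\qquad\delta(p,\sigma)=J(p,\sigma)-\bar\omega_p(\sigma)\ge0,\\
\bd(y,\sigma)=\rho^2+\rho^{-N}\int_{\bB_{2\rho}(y)}\delta(p,\sigma)\,dp .
\end{gather*}

\subsection{Proof of Proposition \ref{p:cal}: Step 2}
To prove \eqref{e:d} we compare $T$ with its translates. Fix $\zeta\in C_c^\infty(\bB_5,[0,1])$ equal to $1$ on $\bB_4$. For $|h|\le2\rho$ let
\[
g_h(y)=\p(y+\zeta(y)h),\qquad j_h(y,\sigma)=|\Lambda^2Dg_h(y)\,\sigma| .
\]
If $\sigma\subset T_y\Sigma$, then $j_0=1$. So, for $\rho_0$ small, $j_h$ is a smooth function of $h$ and $j_h+j_{-h}\le2+C\rho^2$. The form $g_h^*\alpha-\alpha$ has compact support in $\Sigma\cap\bB_5$, and thus $T(g_h^*\omega-\omega)=0$. Using \eqref{e:dual}, we find
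\[
\sum_\pm\int_{\bB_5}\big(j_{\pm h}-g_{\pm h}^*\omega(\sigma)\big)\,dV=\int_{\bB_5}\big(j_h+j_{-h}-2\omega(\sigma)\big)\,dV\le C\rho^2 .
\]
The integrands on the left are nonnegative, and for $y\in\bB_4$ they are equal to $\delta(y\pm h,\sigma)$. Averaging over $h\in\bB_{2\rho}$ gives \eqref{e:d}.

\subsection{Proof of Proposition \ref{p:cal}: Step 3}
Let $\varphi\ge0$ be an even mollifier supported in $\bB_1$ and set $\omega_\rho=\bar\omega*\varphi_\rho$. This is a closed form on $\bB_4$. Fix $x\in\Sigma\cap\bB_3$, and recall that $D\p(x)$ is the orthogonal projection on $T_x\Sigma$.

The function $J^2$ is smooth in $p$, uniformly in $\sigma$, and $\varphi$ is even. For every $\sigma$ we thus have
\[
\omega_\rho(x)(\sigma)\le\big(J^2(\cdot,\sigma)*\varphi_\rho\big)^{1/2}(x)\le\big(J(x,\sigma)^2+C\rho^2\big)^{1/2}\le1+C_0\rho^2 .
\]
We define $A=\omega_\rho/(1+C_0\rho^2)$, so that (i) holds.

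Let $y$ and $\sigma$ be as in (ii). The components of unit vectors of $\sigma$ normal to $T_x\Sigma$ are $O(\rho)$, hence $J(x,\sigma)\ge1-C\rho^2$. Moreover $J(\cdot,\sigma)\ge\frac12$ on $\bB_\rho(x)$, where it is therefore smooth with uniform bounds. Since $\bB_\rho(x)\subset\bB_{2\rho}(y)$,
\[
\omega_\rho(x)(\sigma)=J(\cdot,\sigma)*\varphi_\rho(x)-\delta(\cdot,\sigma)*\varphi_\rho(x)\ge1-C\rho^2-C\,\bd(y,\sigma).
\]
This proves (ii), because $\bd\ge\rho^2$.

For (iii), write $\tau=\xi\wedge\xi'$ with $\xi,\xi'$ orthonormal. We claim that
\begin{equation}\label{e:contract}
|\bar\omega_p(\xi,e)-\langle\xi',e\rangle|\le C\big(\delta(p,\tau)^{1/2}+\rho\big)|e|\qquad\forall\,p\in\bB_\rho(x),\ e\in\R^N .
\end{equation}
Let $\hat\xi,\hat\xi'$ be obtained by orthonormalizing $D\p(p)\xi$ and $D\p(p)\xi'$. They differ from $\xi,\xi'$ by $O(\rho)$. The covector $\omega_{\p(p)}(\hat\xi,\cdot)$ has norm at most $1$, and its value on $\hat\xi'$ is $1-\delta/J$. Its distance from $\langle\hat\xi',\cdot\rangle$ is thus at most $(2\delta/J)^{1/2}$. Evaluating it on $D\p(p)e=D\p(x)e+O(\rho|e|)$ gives \eqref{e:contract}.

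The derivatives of $\varphi_\rho$ have zero integral. So \eqref{e:contract} and the Cauchy--Schwarz inequality yield, for all unit vectors $e,e'$,
\[
|(D_e\omega_\rho)(x)(\xi,e')|\le C\rho^{-1}\,\bd(x,\tau)^{1/2}.
\]
Finally $d\omega_\rho=0$, and therefore
\[
(D_\xi\omega_\rho)(e,e')=(D_e\omega_\rho)(\xi,e')-(D_{e'}\omega_\rho)(\xi,e).
\]
This proves (iii). \qed

\section{Almost monotonicity of the frequency function}\label{s:freq}

From now on $z=y-x$. We fix $f\in C_c^\infty(\bB_3,[0,1])$ equal to $1$ on $\bB_2$, and the function $k(s)=(1-s)_+^4$, which satisfies $0\le k\le-k'$. Define
\[
\bD_\rho(x,\tau)=\frac1{\rho^4}\int_{\bB_\rho(x)}|\tau-\sigma|^2\,dV(y,\sigma),\qquad
\bH_\rho(x)=\frac1{\rho^4}\int_{\bB_\rho(x)}|z^{\perp\sigma}|^2\,dV(y,\sigma)
\]
and the frequency function
\[
\bI(\rho)=\frac1{2\rho^4}\iint f(x)^2\,k\Big(\frac{|z|^2}{\rho^2}\Big)\,|\tau-\sigma|^2\,dV(x,\tau)\,dV(y,\sigma).
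\]
The latter is of class $C^1$ for $\rho>0$. By Fubini's theorem and Lemma \ref{l:basic}(ii),
\begin{equation}\label{e:H}
\int_0^s\bH_\rho(x)\,\frac{d\rho}\rho\le m_s(x)\le C\qquad\forall\,x\in\bB_4,\ s\le1 .
\end{equation}

\begin{proposition}[Almost monotonicity]\label{p:mono}
For every $\rho\le\rho_0$,
\begin{equation}\label{e:mono}
-\rho\,\bI'(\rho)\le C+C\,\bI(\rho)^{1/2}\Big(\int_{\bB_3}\bH_\rho\,d\mu\Big)^{1/2}.
\end{equation}
\end{proposition}

\begin{corollary}\label{c:log}
For every $\rho\le\rho_0/2$ we have $\int_{\bB_2}\bD_\rho\,dV\le C\log(1/\rho)$.
\end{corollary}

The idea of the proof is that the image of $T\times T$ under $(x,y)\mapsto y-x$ is almost calibrated, at scale $\rho$, by a $4$-form built from $A$. Then \eqref{e:mono} is its monotonicity formula at the origin.

\subsection{Proof of Proposition \ref{p:mono}: Step 1}
Fix $\rho$ and let $A$, $\bd$ be given by Proposition \ref{p:cal}. Let $W_x=W(A(x))$ be the $4$-form of Lemma \ref{l:retract}.

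Take $x\in\Sigma\cap\bB_3$ and $y\in\Sigma$ with $|z|<\rho$, and planes $\tau=\xi\wedge\xi'\subset T_x\Sigma$ and $\sigma=\eta\wedge\eta'\subset T_y\Sigma$ with orthonormal bases. Set
\[
t=\tfrac12|\tau-\sigma|^2,\qquad\kappa=\bd(x,\tau)+\bd(y,\sigma).
\]
Choose a $4$-dimensional subspace $E$ containing $\tau$ and $\sigma$, and a unit $4$-vector $\vec E$ orienting it such that $\tau\wedge\sigma=|\tau\wedge\sigma|\,\vec E$. Split $z=z_1+z_2$ with $z_1\in E$ and $z_2\perp E$.

By Proposition \ref{p:cal}(i) and (ii), Lemma \ref{l:retract}(i) and (ii), and Lemma \ref{l:planes}, the form $W_x$ has comass at most $1$ and
\begin{equation}\label{e:W1}
|\tau\wedge\sigma|\le t,\qquad W_x(\tau\wedge\sigma)\ge t-C_1\kappa .
\end{equation}
It follows that
\begin{equation}\label{e:W2}
t\,\big(1-W_x(\vec E)\big)\le2C_1\kappa .
\end{equation}
Indeed, this is clear if $t\le C_1\kappa$. Otherwise $W_x(\vec E)>0$, and so $t\,W_x(\vec E)\ge W_x(\tau\wedge\sigma)\ge t-C_1\kappa$.

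We next estimate
\[
Y:=-(D_\xi W)_x(z\wedge\xi'\wedge\sigma)+(D_{\xi'}W)_x(z\wedge\xi\wedge\sigma).
\]
By \eqref{e:tilt}, the $4$-vector $z_1\wedge\xi'\wedge\sigma$ is a multiple of $\vec E$ of norm at most $\rho\sqrt{2t}$. By Lemma \ref{l:retract}(iii) and Proposition \ref{p:cal}(iii),
\[
|(D_\xi W)_x(\vec E)|\le C\big(1-W_x(\vec E)\big)^{1/2}\rho^{-1}\kappa^{1/2}.
\]
The same holds with $\xi$ and $\xi'$ exchanged. In view of \eqref{e:W2}, the contribution of $z_1$ to $Y$ is therefore at most $C\kappa$. The contribution of $z_2$ is at most $C|z_2|\,t^{1/2}\rho^{-1}\kappa^{1/2}$, again by \eqref{e:tilt} and Proposition \ref{p:cal}(iii). Hence
\begin{equation}\label{e:Y}
|Y|\le t\,\frac{|z_2|^2}{\rho^2}+C\kappa .
\end{equation}

\subsection{Proof of Proposition \ref{p:mono}: Step 2}
Let $k$ and $k'$ be evaluated at $|z|^2/\rho^2$. On $\bB_4\times\R^N$ consider the $3$-form
\[
\beta(v_1,v_2,v_3)=k\;W_x\big(z\wedge dz(v_1)\wedge dz(v_2)\wedge dz(v_3)\big),\qquad dz=dy-dx .
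\]
Denote by $\tau\times\sigma$ the $4$-vector $(\xi,0)\wedge(\xi',0)\wedge(0,\eta)\wedge(0,\eta')$, which $dz$ maps to $\tau\wedge\sigma$. For a constant $4$-form $W$ one has $d(\iota_zW)=4W$. Therefore
\begin{equation}\label{e:dbeta}
d\beta(\tau\times\sigma)=4k\,W_x(\tau\wedge\sigma)+\frac{2k'}{\rho^2}\,W_x\big(z\wedge\iota_z(\tau\wedge\sigma)\big)+k\,Y .
\end{equation}
Here the contraction $\iota_z(\tau\wedge\sigma)$ is a simple $3$-vector of norm $|z_1|\,|\tau\wedge\sigma|$. Since $W_x$ has comass at most $1$,
\[
W_x\big(z\wedge\iota_z(\tau\wedge\sigma)\big)\le t\,|z|\,|z_1|\le t\big(|z|^2-\tfrac12|z_2|^2\big).
\]
We insert this inequality, \eqref{e:W1} and \eqref{e:Y} in \eqref{e:dbeta}. As $k\le-k'$, the terms containing $|z_2|^2$ have a nonnegative sum, and we are left with
\begin{equation}\label{e:point}
d\beta(\tau\times\sigma)\ge\Big(4k+2k'\frac{|z|^2}{\rho^2}\Big)t-C\kappa=-\rho^5\,\partial_\rho\big(\rho^{-4}k\big)\,t-C\kappa .
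\end{equation}
For $|z|\ge\rho$, both $d\beta$ and $\partial_\rho(\rho^{-4}k)$ vanish.

\subsection{Proof of Proposition \ref{p:mono}: Step 3}
The form $f(x)^2\beta$ is of class $C^1$ and has compact support in $\bB_3\times\bB_4$. Since $\partial(T\times T)=0$,
\[
\iint f^2\,d\beta(\tau\times\sigma)\,dV\,dV=-2\iint f\,(df\wedge\beta)(\tau\times\sigma)\,dV\,dV .
\]
By \eqref{e:d} and the quadratic area bound, the integral of $f^2\kappa$ over $\{|z|<\rho\}$ is at most $C\rho^4$. So, by \eqref{e:point}, the left hand side is at least $-\rho^5\,\bI'(\rho)-C\rho^4$.

On the right hand side, $df$ acts only on the first two vectors, so that \eqref{e:tilt} gives
\[
|(df\wedge\beta)(\tau\times\sigma)|\le Ck\,\big(|z\wedge\xi\wedge\sigma|+|z\wedge\xi'\wedge\sigma|\big)\le Ck\,|z^{\perp\sigma}|\,t^{1/2}.
\]
The Cauchy--Schwarz inequality now yields \eqref{e:mono}. Note that $A$ does not appear in \eqref{e:mono}, so it is harmless that $A$ was chosen anew for each $\rho$. \qed

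\subsection{Proof of Corollary \ref{c:log}}
Fix $r\le\rho_0$, and set $\ell=\log(\rho_0/r)$ and $\bI^*=\max_{[r,\rho_0]}\bI$. Divide \eqref{e:mono} by $\rho$ and integrate. Using $\bI(\rho_0)\le C$, the Cauchy--Schwarz inequality and \eqref{e:H}, we obtain
\[
\bI^*\le C(1+\ell)+C(\ell\,\bI^*)^{1/2}.
\]
Hence $\bI(r)\le C(1+\ell)$. Since $k\ge(3/4)^4$ on $[0,\frac14]$, we have $\int_{\bB_2}\bD_\rho\,dV\le C\,\bI(2\rho)$, and the claim follows. \qed

\section{Density ratios and proof of Theorem \ref{t:key}}\label{s:end}

For $x\in\bB_2$ and $\rho\le\rho_1:=\rho_0/2$ we define
\[
F_\rho(x)=\frac5{\pi\rho^2}\int k\Big(\frac{|y-x|^2}{\rho^2}\Big)\,d\mu(y),\qquad
u_L=\frac1L\int_{\rho_1e^{-L}}^{\rho_1}F_\rho\,\frac{d\rho}\rho .
\]
These functions are of class $C^1$, nonnegative and uniformly bounded. Moreover $F_\rho\to\Theta$ pointwise as $\rho\downarrow0$, and so $u_L\to\Theta$ pointwise as $L\to\infty$. It remains to prove \eqref{e:key}.

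\subsection{Step 1: the tangential gradient}
We claim that, for $x\in\Sigma\cap\bB_2$ and $\tau\subset T_x\Sigma$,
\begin{equation}\label{e:grad}
|\nabla_\tau F_\rho(x)|\le C\,\bD_\rho(x,\tau)^{1/2}\,\bH_\rho(x)^{1/2}+C\rho .
\end{equation}
Let $\xi\in\tau$ be a unit vector. Then
\[
D_\xi F_\rho(x)=-\frac{10}{\pi\rho^4}\int k'\,\langle z,\xi\rangle\,d\mu(y).
\]
Apply Lemma \ref{l:basic}(i) to $X(y)=k(|z|^2/\rho^2)\,\xi$. Since $\xi\in T_x\Sigma$, we have $|X^N|\le C\rho$ on $\Sigma\cap\bB_\rho(x)$. Therefore
\[
\Big|\int k'\,\langle z-z^{\perp\sigma},\xi\rangle\,dV(y,\sigma)\Big|\le C\rho^5 .
\]
Up to an error $C\rho$, we can thus replace $\langle z,\xi\rangle$ in the formula for $D_\xi F_\rho$ with $\langle z^{\perp\sigma},\xi\rangle=\langle z^{\perp\sigma},\xi^{\perp\sigma}\rangle$. Now \eqref{e:grad} follows from \eqref{e:tilt} and the Cauchy--Schwarz inequality.

\subsection{Step 2: conclusion}
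Set
\[
G_L(x,\tau)=\frac1{L^2}\int_{\rho_1e^{-L}}^{\rho_1}\bD_\rho(x,\tau)\,\frac{d\rho}\rho .
\]
By Corollary \ref{c:log}, $\int_{\bB_2}G_L\,dV\le C$ for all $L\ge1$. Fix $s\le\rho_1$. The scales $\rho\ge s$ contribute at most $C(s)/L$ to $|\nabla u_L|$. For the smaller scales we use \eqref{e:grad}, the Cauchy--Schwarz inequality in $\rho$ and \eqref{e:H}. This gives
\[
|\nabla_\tau u_L(x)|\le C\,G_L(x,\tau)^{1/2}\,m_s(x)^{1/2}+\frac{C(s)}L .
\]
Since $m_s\le C$, the first statement in \eqref{e:key} follows. Integrating, we also get
\[
\limsup_{L\to\infty}\int_{\bB_2}|\nabla_\tau u_L|\,dV\le C\Big(\int_{\bB_2}m_s\,d\mu\Big)^{1/2}.
\]
For every $x$, $m_s(x)$ decreases to $0$ as $s\downarrow0$, being the integral of an integrable function over a shrinking punctured ball. By dominated convergence the right hand side tends to $0$. This proves the second statement in \eqref{e:key}, and with it Theorem \ref{t:key}. \qed

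\appendix

\section{Two lemmas on $2$-forms}

\begin{lemma}\label{l:planes}
Let $\omega$ be a $2$-form on $\R^N$ with $\|\omega\|\le1$. Then $\frac12\omega\wedge\omega$ has comass at most $1$. If $\tau,\sigma$ are unit simple $2$-vectors, $t=\frac12|\tau-\sigma|^2$ and $\delta=2-\omega(\tau)-\omega(\sigma)$, then
\[
t-2\delta\le\tfrac12(\omega\wedge\omega)(\tau\wedge\sigma)\le|\tau\wedge\sigma|\le t .
\]
\end{lemma}

\begin{proof}
By restriction we may assume $N=4$. Split $\Lambda^2\R^4=\Lambda^+\oplus\Lambda^-$. The unit simple $2$-vectors are exactly the sums $(n_++n_-)/\sqrt2$ with $n_\pm\in\Lambda^\pm$ of unit length. Write
\[
\tau=\frac{n_++n_-}{\sqrt2},\qquad\sigma=\frac{n_+'+n_-'}{\sqrt2},\qquad\omega=\sqrt2\,(p\,m_++q\,m_-),
\]
where $p,q\ge0$ and $m_\pm\in\Lambda^\pm$ have unit length. Then $\|\omega\|=p+q$ and $\frac12\omega\wedge\omega=(p^2-q^2)\operatorname{vol}$, which gives the bound on the comass. With $d_\pm=|n_\pm-n'_\pm|\le2$ we have
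\[
t=\tfrac14(d_+^2+d_-^2),\qquad\tau\wedge\sigma=\tfrac14(d_-^2-d_+^2)\operatorname{vol},
\]
so that $|\tau\wedge\sigma|\le t$. Put $e=1-p-q\ge0$. Since
\[
1-\omega(\tau)=e+\tfrac p2|m_+-n_+|^2+\tfrac q2|m_--n_-|^2,
\]
and similarly for $\sigma$, we get $\delta\ge2e+\frac14(pd_+^2+qd_-^2)$. Moreover $p^2-q^2\ge1-2e-2q$ and $q^2-p^2\ge1-2e-2p$. Hence
\begin{align*}
\tfrac12(\omega\wedge\omega)(\tau\wedge\sigma)&=\tfrac14\big[(p^2-q^2)d_-^2+(q^2-p^2)d_+^2\big]\\
&\ge t-4e-\tfrac12(pd_+^2+qd_-^2)\ge t-2\delta .\qedhere
\end{align*}
\end{proof}

The second lemma replaces a form with one which depends on it only to second order on calibrated planes. This is what allows us to control the contribution of $z_1$ in \eqref{e:Y}.

\begin{lemma}\label{l:retract}
For a skew matrix $A$ set $\Gamma(A)=\frac12(3A+A^3)$ and $W(A)=\frac12\Gamma(A)\wedge\Gamma(A)$.
\begin{itemize}
\item[(i)] If $\|A\|\le2$, then $\Gamma(A)$ and $W(A)$ have comass at most $1$.
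\item[(ii)] If $\|A\|\le1$, then $1-\Gamma(A)(\sigma)\le3\,(1-A(\sigma))$ for every unit simple $2$-vector $\sigma$.
\item[(iii)] If $\|A\|\le1$ and $\vec E$ is a unit simple $4$-vector, then for every skew matrix $B$
\[
|DW(A)[B](\vec E)|\le C(N)\,\big(1-W(A)(\vec E)\big)^{1/2}\,\|B\| .
\]
\end{itemize}
\end{lemma}

\begin{proof}
If $A$ has eigenvalues $\pm i\lambda$, then $\Gamma(A)$ has eigenvalues $\pm i\lambda(3-\lambda^2)/2$. These have modulus at most $1$ for $|\lambda|\le2$. Together with Lemma \ref{l:planes}, this gives (i).

For (ii), let $\sigma=\eta\wedge\eta'$ with $\eta,\eta'$ orthonormal, and let $\delta=1-\langle A\eta,\eta'\rangle$. Both $|A\eta-\eta'|$ and $|A\eta'+\eta|$ are at most $\sqrt{2\delta}$. Thus $v=(\mathrm{Id}+A^2)\eta$ satisfies $|v|\le2\sqrt{2\delta}$, while $\langle v,\eta\rangle=1-|A\eta|^2\ge0$. We conclude that
\[
2\big(\Gamma(A)-A\big)(\sigma)=\langle Av,\eta'\rangle=\langle v,\eta\rangle-\langle v,A\eta'+\eta\rangle\ge-4\delta .
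\]

For (iii), let $\|B\|=1$ and $G(s)=1-W(A+sB)(\vec E)$. By (i), $0\le G\le2$ on $[-1,1]$. Moreover $|G''|\le C(N)$ there, so that $0\le G(0)+sG'(0)+Cs^2$. If $G(0)=0$, then $G'(0)=0$. Otherwise the choices $s=\pm(G(0)/2)^{1/2}$ give $|G'(0)|\le C\,G(0)^{1/2}$.
\end{proof}

\end{document}
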